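\documentclass[11pt]{article}

\usepackage{amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{lem:knapsack}{Lemma~\ref*{lem:knapsack}}

\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\mathbf a}
\newcommand{\pb}{\mathbf b}
\newcommand{\NC}{\mathsf{NC}}

\allowdisplaybreaks

\begin{document}

\title{Logarithmic Depth Monotone Formulas for\\ Weighted Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The majority function has monotone formulas of polynomial size.
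For threshold functions with arbitrary nonnegative weights, the best known bound has been
$n^{O(\log n)}$, due to Beimel and Weinreb.
We show that every such function has a monotone formula of depth $O(\log n)$, and hence of polynomial size.
The formula can be built from the weights in polynomial time.
It follows that every weighted threshold access structure has a perfect linear secret sharing scheme
with shares of polynomial size.
It also follows that minimum knapsack has a linear programming relaxation of polynomial size
with integrality gap $2+\varepsilon$.
The proof adapts a level-by-level weighting that Arora, Gupta, Gurjar and Tewari used to isolate perfect matchings.
\end{abstract}

\section{Introduction}
Weighted voting is among the simplest ways of combining bits, and it appears throughout
circuit complexity, cryptography and optimization.

\begin{definition}
A function $f \colon \{0,1\}^n \to \{0,1\}$ is a \emph{weighted threshold function} if there are reals
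$w_1, \dots, w_n \ge 0$ and $\theta$ such that $f(x)=1$ exactly when $\sum_i w_i x_i \ge \theta$.
\end{definition}

The weights are nonnegative, so $f$ is monotone. One would like to compute it efficiently with AND and OR gates alone.
This question has two versions:
\begin{itemize}[noitemsep]
\item Does $f$ have a monotone \emph{circuit} of polynomial size?
\item Does $f$ have a monotone \emph{formula} of polynomial size?
\end{itemize}

When the weights are polynomially bounded integers, both answers are positive, by the sorting network of
Ajtai, Koml\'os and Szemer\'edi \cite{AKS83} or by Valiant's formula for majority \cite{Val84}.
In general, integer weights of magnitude $2^{\Theta(n \log n)}$ are sufficient \cite{Mur71} and can be necessary \cite{Has94}.
Large weights are harmless if negations are allowed, since a weighted gate can then be simulated by a
polynomial-size majority circuit of depth two \cite{GHR92,GK98}.
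The search for a monotone simulation goes back to Goldmann and Karpinski \cite{GK98}.
Chen, Oliveira and Servedio \cite{COS17} proved that none exists with polynomial size and constant depth.

Beimel and Weinreb \cite{BW06} settled the first version.
Their circuits have polynomial size and depth $O(\log^2 n)$, which gives formulas of size $n^{O(\log n)}$.
Servedio \cite{Ser04} showed that polynomial-size formulas can \emph{approximate} $f$ to any constant error.
To our knowledge, the bound of \cite{BW06} has not been improved for exact computation, and the second version has remained open.
We settle it.

\begin{theorem}
\label{thm:main}
Every weighted threshold function on $n$ variables has a monotone formula of depth $O(\log n)$, and thus of size $n^{O(1)}$.
Given rational weights and a rational threshold in binary, such a formula can be constructed in deterministic polynomial time.
\end{theorem}

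The constants do not depend on the weights.
The depth is optimal up to a constant factor for any function that depends on all its variables.
Through known connections \cite{BL88,BFHS18}, the theorem answers two further questions.

\begin{corollary}
\label{cor:main}
The following hold for arbitrary nonnegative weights.
\begin{itemize}[noitemsep]
\item Every non-constant weighted threshold access structure on $n$ parties has a perfect linear secret sharing scheme,
over any finite field, in which the shares consist of $n^{O(1)}$ field elements in total.
\item For every $\varepsilon \in (0,1)$, every minimum knapsack instance on $n$ items has an extended formulation of size
$n^{O(1)}/\varepsilon$, independent of the costs, with integrality gap at most $2+\varepsilon$.
\item Monotone circuits of constant depth and polynomial size with weighted threshold gates compute only functions in monotone $\NC^1$.
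\end{itemize}
\end{corollary}

Weighted secret sharing was considered already by Shamir \cite{Sha79}, whose shares grow linearly with the weights.
The best perfect scheme known for arbitrary weights has shares of size $n^{O(\log n)}$ \cite{BW06}.
Smaller shares have been obtained by assuming one-way functions \cite{BW06},
by leaving a gap between the privacy and reconstruction thresholds \cite{BHS23,GJM23},
or by approximating the access structure \cite{FG24}.
Corollary~\ref{cor:main} needs none of these relaxations.
For minimum knapsack, the exponentially many knapsack cover inequalities give integrality gap $2$ \cite{CFLP00}.
Bazzi, Fiorini, Huang and Svensson \cite{BFHS18} reached gap $2+\varepsilon$ with size
$(1/\varepsilon)^{O(1)} n^{O(\log n)}$. The $\log n$ in their exponent comes from \cite{BW06}.

\paragraph{Main Idea:}
Our starting point is the weight assignment of Arora, Gupta, Gurjar and Tewari \cite{AGGT14} for
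$K_{3,3}$-free and $K_5$-free graphs.
They replace a deep decomposition by a hierarchy of $O(\log n)$ levels, and arrange that contributions
grow by only a constant factor from one level to the next.
Scaling the levels by the powers of a constant then prevents cancellation and keeps all weights polynomial.
(A scaling of this kind also appears in Hoza's recent proof of $\mathsf{NL}=\mathsf{UL}$; see \cite{PV26}.)
We apply this plan to the chain of carries in the sum $\sum_i w_i x_i$.

It helps to think of the Karchmer--Wigderson game \cite{KW90}.
Alice holds $x \in f^{-1}(1)$, Bob holds $y \in f^{-1}(0)$, and they want an $i$ with $x_i > y_i$.
As in \cite{BW06}, both add up their weights digit by digit.
Let $\delta_j$ be one plus the difference between Bob's and Alice's carries at position $j$.
The first entry of $\delta$ is positive and the last is not.
The game reduces to one with small weights as soon as the players find a negative entry,
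or a positive entry followed by a nonpositive one.
Binary search finds such a place with $O(\log n)$ comparisons of $O(\log n)$ bits each.

To do better, the players first act as if $\delta \ge 0$.
The last positive entry is then the smallest root of the convex function $\sum_j \max(j-t,0)\,\delta_j$,
and they approach it from the left by Newton's method.
As in Radzik's analysis of that method \cite{Rad92}, the product of value and slope falls geometrically,
so there are $O(\log n)$ rounds.
Rough estimates of the value and slope are enough.
Since upper bounds are known from the previous round, a few residues modulo $8$ provide these estimates.
(Brodal and Husfeldt \cite{BH96} similarly spend $O(1)$ bits per level in the non-monotone game for symmetric functions.)

If $\delta$ has negative entries, a residue may wrap around unnoticed.
The players must then locate a round that went wrong, and binary search over the rounds would cost
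$O(\log n \log\log n)$ bits.
This is where we use the weighting of \cite{AGGT14}.
Unless a round exposes a negative entry, it multiplies the amount of wrap-around by at most $21$.
We scale the rounds by the powers of $21$, so that an error at the end forces one weighted sum to be positive.
Its coefficients are polynomial, so a single majority formula finds a faulty round.

In Section~\ref{sec:prelim}, we set up two rules for composing formulas, which let us build the formula directly.
Section~\ref{sec:separation} carries out the construction for abstract sequences under two assumptions.
In Section~\ref{sec:threshold}, we check these assumptions for carries and derive Corollary~\ref{cor:main}.

\section{Preliminaries}
\label{sec:prelim}

A \emph{formula} will always be monotone: it is a binary tree of AND and OR gates whose leaves are variables or constants.
Its size is the number of leaves. Logarithms are to base $2$.
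We use the following consequence of the AKS sorting network.

\begin{theorem}[\cite{AKS83}]
\label{thm:aks}
For all integers $r \ge 2$ and $z$, the function $[\,u_1 + \dots + u_r \ge z\,]$ on $r$ bits has a formula of depth $O(\log r)$,
which can be constructed in time polynomial in $r$.
\end{theorem}

\subsection{Profiles and Boxes}
Fix integers $n,m \ge 1$ and put $\ell = \lceil \log ((n+1)(m+1)) \rceil$.
Vectors of length $m+1$ are indexed by $0,1,\dots,m$. Define
\begin{align*}
\A &= \{ a \in \{0,\dots,n\}^{m+1} : a_0 = 0,\ a_m \ge 1 \}, \\
\B &= \{ b \in \{1,\dots,n+1\}^{m+1} : b_0 = b_m = 1 \}.
\end{align*}
For $a \in \A$ and $b \in \B$ we always write $\delta = b-a$. Thus
\begin{equation}
\label{eq:delta}
\delta_0 = 1, \qquad \delta_m \le 0, \qquad \delta_i \le n+1 \text{ for all } i.
\end{equation}
Let $X, Y \subseteq \{0,1\}^n$, and suppose that each $x \in X$ has a \emph{profile} $\pa(x) \in \A$
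and each $y \in Y$ has a profile $\pb(y) \in \B$.

\begin{definition}[Box]
A \emph{box} is a pair $(A,B)$ with $A \subseteq \A$ and $B \subseteq \B$.
A formula \emph{separates} it if the formula is $1$ on every $x \in X$ with $\pa(x) \in A$,
and $0$ on every $y \in Y$ with $\pb(y) \in B$.
The box is \emph{void} if $A$ or $B$ is empty.
\end{definition}

A void box is separated by the constant $0$ if $A$ is empty, and by the constant $1$ otherwise.
A formula that separates a box also separates every box contained in it.
We say that a statement holds \emph{on} a box if it holds for all $(a,b) \in A \times B$.
If a statement and its negation both hold on a box, the box is void.

\subsection{Composing Formulas}
\begin{observation}
\label{obs:split}
Let $A = A_1 \cup \dots \cup A_r$ and $B = B_1 \cup \dots \cup B_s$.
If $F_{ij}$ separates $(A_i,B_j)$ for all $i,j$, then $\bigvee_i \bigwedge_j F_{ij}$ separates $(A,B)$.
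\end{observation}

To \emph{reveal} a function of $a$ and a function of $b$ means to split $A$ and $B$ according to their values and
apply Observation~\ref{obs:split}.
If the values lie in known sets of sizes $r$ and $s$, this adds $\lceil \log r \rceil + \lceil \log s \rceil$ to the depth.
The second rule picks out a positive term of a positive sum.

\begin{lemma}
\label{lem:count}
Let $(A,B)$ be a box. Let $p_1,\dots,p_r$ be functions on $A$ and $q_1,\dots,q_r$ be functions on $B$,
all with integer values in $[-R,R]$, where $R \ge 1$ is an integer.
Suppose $\sum_i p_i(a) > \sum_i q_i(b)$ on the box.
Suppose also that for every $i$ and every integer $c \in (-R,R]$, a formula $F_{i,c}$ of depth at most $D$ separates
\[
\bigl(\{a \in A : p_i(a) \ge c\},\ \{b \in B : q_i(b) < c\}\bigr).
\]
Then $(A,B)$ is separated in depth $D + O(\log (2rR))$.
\end{lemma}
\begin{proof}
Reveal $z = \sum_i p_i(a)$ and $z' = \sum_i q_i(b)$. If $z \le z'$, the resulting box is void.
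Otherwise, use Theorem~\ref{thm:aks} to test whether at least $z + rR$ of the $2rR$ formulas $F_{i,c}$ are true.
On an input with profile $a$, at least $p_i(a)+R$ of the formulas with index $i$ are true, so the test succeeds.
On an input with profile $b$, at most $q_i(b)+R$ of them are true. The total is then at most $z'+rR$, so the test fails.
\end{proof}

\section{Separating the Profiles}
\label{sec:separation}
In this section we separate the whole box $(\A,\B)$.
We assume that formulas of depth at most $d$ are given for two kinds of boxes.

\begin{enumerate}[noitemsep]
\item For every index $j$ and integer $c$, the box $(\{a : a_j \ge c\}, \{b : b_j < c\})$.
\item For every $j<m$ and all integers $u < v$ and $u' \ge v'$, the box
\[ (\{a : a_j = u,\ a_{j+1} = u'\},\ \{b : b_j = v,\ b_{j+1} = v'\}). \]
\end{enumerate}

On a box of the first kind $\delta_j<0$, and on a box of the second kind $\delta_j > 0 \ge \delta_{j+1}$.

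\begin{theorem}
\label{thm:separate}
Under these assumptions, $(\A,\B)$ is separated by a formula of depth $d + O(\ell)$.
It can be constructed in time polynomial in $n$, $m$ and the sizes of the given formulas.
\end{theorem}

\subsection{Inspecting a Box}
\label{sec:inspect}
For a real $t \ge -1$, define $\sigma_t, \omega_t \in \R^{m+1}$ by
\[
\sigma_t(i) = \begin{cases} 1 & \text{if } i>t,\\ 0 & \text{otherwise,}\end{cases}
\qquad\qquad
\omega_t(i) = \max(i-t,0).
\]
For $L \ge 0$, the following inequalities hold in every coordinate:
\begin{equation}
\label{eq:convex}
0 \le \sigma_{t+L} \le \sigma_t, \qquad
\omega_t - L\sigma_t \ \le\ \omega_{t+L} \ \le\ \omega_t - L \sigma_{t+L}.
\end{equation}
Indeed, the second chain consists of equalities when $i \le t$ or $i>t+L$, and otherwise it reads $i-t-L \le 0 \le i-t$.
Write
\[
T(t) = \ip{\sigma_t}{\delta}, \qquad U(t) = \ip{\omega_t}{\delta}, \qquad
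S_t(a) = \Bigl(\sum_{i>t} a_i,\ \sum_{i>t} i\,a_i \Bigr),
\]
and define $S_t(b)$ in the same way. Note that $T(t)$ is an integer, and that $S_t$ has only $2^{O(\ell)}$ possible values.

We would like to take the inner product of inequalities like \eqref{eq:convex} with $\delta$, although $\delta$ may have negative entries.
The next lemma allows this for a bounded number of points $t$ at a time.
A finite set $Z \subseteq [-1,\infty)$ cuts $\{0,\dots,m\}$ into intervals, called \emph{cells}:
there is a cut between $i$ and $i+1$ when $\floor{z} = i$ for some $z \in Z$.

\begin{definition}
A vector $\varphi \in \R^{m+1}$ is \emph{$Z$-affine} if $\varphi(i)$ is an affine function of $i$ on every cell.
The vector $\delta$ is \emph{$Z$-positive} if $\ip{\varphi}{\delta} \ge 0$ for every $Z$-affine $\varphi \ge 0$.
\end{definition}

The $Z$-affine vectors form a linear space, which contains $\sigma_z$ and $\omega_z$ for all $z \in Z$.
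To \emph{inspect} a box at $Z$ means to reveal $S_z(a)$ and $S_z(b)$ for all $z \in Z \cup \{-1\}$.
We only use sets with $\abs{Z} \le 7$, so an inspection adds $O(\ell)$ to the depth.

\begin{lemma}
\label{lem:inspect}
On each box produced by an inspection at $Z$, the numbers $\ip{\varphi}{a}$ and $\ip{\varphi}{b}$ are determined by
the revealed values, for every $Z$-affine $\varphi$.
Moreover, either $\delta$ is $Z$-positive on this box, or the box is separated in depth $d+O(\ell)$.
\end{lemma}
\begin{proof}
For each cell $I$, the sums $\sum_{i \in I} a_i$ and $\sum_{i \in I} i\,a_i$ are differences of revealed values,
and likewise for $b$. This gives the first claim.

With a cell $\{i_0\}$ associate the unit vector at $i_0$.
With a cell $\{i_0,\dots,i_1\}$, where $i_0<i_1$, associate the two vectors that equal $i-i_0$ and $i_1-i$ on the cell and vanish elsewhere.
Call these vectors \emph{hats}. Every nonnegative $Z$-affine vector is a nonnegative combination of hats.
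So if $\ip{h}{\delta} \ge 0$ for all hats $h$, then $\delta$ is $Z$-positive.

Otherwise, some hat $h$ has $\ip{h}{a} > \ip{h}{b}$ on the box. Its entries are integers between $0$ and $m$.
Apply Lemma~\ref{lem:count} to the list that contains the pair of coordinate functions $(a_i,b_i)$ exactly $h(i)$ times, for each $i$.
Here $r \le (m+1)^2$ and $R = n+1$, and the first assumption supplies the formulas $F_{i,c}$.
\end{proof}

\subsection{The Search}
\label{sec:search}
The top of the formula consists of rounds $0,1,\dots,K$, where $K = 12\ell+4$.
Round $k$ starts from a \emph{state} $(t_k,P_k,Q_k)$, which is determined by the values revealed in earlier rounds.
One should think of $P_k$ and $Q_k$ as presumed upper bounds on $T(t_k)$ and $U(t_k)$. The initial state is
\[
t_0 = -1, \qquad P_0 = (n+1)(m+1), \qquad Q_0 = (n+1)(m+1)^2.
\]

\textbf{Readings:}
In round $k$, put $L_k = Q_k/(2P_k)$ and $Z_k = \{t_k,\, t_k+L_k\}$. The round has three \emph{probes},
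\[
\psi_{k,1} = \frac{7}{P_k}\,\sigma_{t_k}, \qquad
\psi_{k,2} = \frac{7}{P_k}\,\sigma_{t_k+L_k}, \qquad
\psi_{k,3} = \frac{7}{Q_k}\,\omega_{t_k},
\]
all nonnegative and $Z_k$-affine.
For each probe $\psi$, we reveal $\floor{\ip{\psi}{a}} \bmod 8$ and $\floor{\ip{\psi}{b}} \bmod 8$.
A round therefore adds $18$ to the depth. Define integers $v_{k,i} \in \{0,\dots,7\}$ and $e_{k,i}$ by
\begin{equation}
\label{eq:reading}
\floor{\ip{\psi_{k,i}}{b}} - \floor{\ip{\psi_{k,i}}{a}} = v_{k,i} + 8e_{k,i}.
\end{equation}
The \emph{reading} $v_{k,i}$ is determined by the revealed residues.
The \emph{overflow} $e_{k,i}$ still depends on $a$ and $b$.
Let $E_k = e_{k,1}+e_{k,2}+e_{k,3}$.

\begin{observation}
\label{obs:reading}
Let $\psi$ be a probe with reading $v$ and overflow $e$.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item $\abs{\ip{\psi}{\delta} - v - 8e} < 1$.
\item If $\ip{\psi}{\delta} \ge 0$, then $e \ge 0$.
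\item If $\ip{\psi}{\delta} \le 7+8r$ for an integer $r$, then $e \le r$.
\end{enumerate}
\end{observation}
\begin{proof}
The left side of \eqref{eq:reading} is either the floor or the ceiling of $\ip{\psi}{\delta}$.
\end{proof}

By \eqref{eq:delta} and the choice of $P_0$ and $Q_0$, every probe of round $0$ has $\ip{\psi}{\delta} \le 7$. Hence
\begin{equation}
\label{eq:start}
E_0 \le 0 .
\end{equation}

\textbf{The next state:}
For $k<K$, round $k$ \emph{stays} if $v_{k,3} \le 4$, and \emph{moves} if $v_{k,3} \ge 5$. We set
\[
(t_{k+1},P_{k+1},Q_{k+1}) =
\begin{cases}
\bigl(t_k,\ \tfrac{8}{7}P_k,\ \tfrac{5}{7}Q_k\bigr) & \text{if it stays,}\\[4pt]
\bigl(t_k+L_k,\ \tfrac{v_{k,2}+1}{7}P_k,\ \tfrac{17-v_{k,2}}{14}Q_k\bigr) & \text{if it moves.}
\end{cases}
\]
We have $(v+1)(17-v) \le 80$ for $v \in \{0,\dots,7\}$.
So, whatever the readings are, $P_{k+1}Q_{k+1} \le \frac{40}{49}P_kQ_k$.
As $(40/49)^4<1/2$ and $P_0Q_0 \le 2^{3\ell}$, we get
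\begin{equation}
\label{eq:product}
P_KQ_K \le 1/2 .
\end{equation}
Also $P_{k+1} \ge P_k/7$ and $Q_{k+1} \ge Q_k/7$.
For $t \ge -1$, the inner products of a profile with $\sigma_t$ and $\omega_t$ are at most $P_0$ and $Q_0$, respectively.
Thus every probe satisfies
\begin{equation}
\label{eq:size}
0 \le \ip{\psi}{a},\ \ip{\psi}{b} \le 7^{K+1}.
\end{equation}

From now on we work inside one box produced by the search. All states, probes and readings are then fixed.

\subsection{Weighting Scheme}
\label{sec:weighting}
We first show that the overflow grows by at most a constant factor per round, unless an inspection of two consecutive rounds
detects a negative entry.

\begin{lemma}
\label{lem:growth}
Let $k<K$. If $\delta$ is $(Z_k \cup Z_{k+1})$-positive, then $E_{k+1} \le 21E_k$.
\end{lemma}
\begin{proof}
We drop the index $k$ and use primes for round $k+1$. Let $\xi_i = \ip{\psi_i}{\delta}$.
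Positivity gives $\xi_i \ge 0$, so $0 \le e_i \le E$ by Observation~\ref{obs:reading}(ii).
By Observation~\ref{obs:reading}(i),
\begin{equation}
\label{eq:window}
v_i - 1 < \xi_i < v_i+1+8E \qquad (i=1,2,3).
\end{equation}
We claim that $\xi'_i \le 7+56E$ for all $i$.
Positivity and \eqref{eq:convex} give $\xi'_2 \le \xi'_1$, so it suffices to bound $\xi'_1$ and $\xi'_3$.

Case 1: The round stays. Then $v_1 \le 7$ and $v_3 \le 4$, and \eqref{eq:window} gives
\[
\xi'_1 = \tfrac78\,\xi_1 < 7+7E, \qquad \xi'_3 = \tfrac75\,\xi_3 < 7+\tfrac{56}{5}E .
\]

Case 2: The round moves. Then $\xi'_1 = 7\xi_2/(v_2+1) < 7+56E$.
Put $\mu = (17-v_2)/2$, so that $\mu \ge 5$ and $Q' = \mu Q/7$.
By positivity, \eqref{eq:convex} and \eqref{eq:window},
\[
U(t+L) \le U(t) - L\,T(t+L) = \frac{Q}{7}\Bigl(\xi_3 - \frac{\xi_2}{2}\Bigr)
< \frac{Q}{7}\Bigl(8+8E-\frac{v_2-1}{2}\Bigr) = \frac{Q}{7}(\mu+8E).
\]
Hence $\xi'_3 = 7U(t+L)/Q' < 7 + 56E/\mu \le 7+\frac{56}{5}E$.

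This proves the claim. Observation~\ref{obs:reading}(iii) now gives $e'_i \le 7E$ for each $i$, and we add these three inequalities.
\end{proof}

Next we weight the rounds geometrically, with the earliest round heaviest.
This lets us handle a positive overflow without knowing where it arose.

\begin{lemma}
\label{lem:overflow}
Let $(A,B)$ be contained in a box produced by the search, and let $k \le K$.
If $E_k>0$ on $(A,B)$, then $(A,B)$ is separated in depth $d+O(\ell)$.
\end{lemma}
\begin{proof}
If $k=0$, the box is void by \eqref{eq:start}. Let $k \ge 1$.
Give the step from round $j$ to round $j+1$ the weight $21^{k-1-j}$.
The weighted sum telescopes, and by \eqref{eq:start},
\begin{equation}
\label{eq:telescope}
\sum_{j=0}^{k-1} 21^{k-1-j}\,(E_{j+1}-21E_j) = E_k - 21^kE_0 > 0
\end{equation}
on the box. Each term splits into a part depending on $a$ and a part depending on $b$. To see this, define
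\[
\alpha_j(a) = \sum_{i=1}^3 \floor{\ip{\psi_{j,i}}{a}}, \qquad
\beta_j(b) = \sum_{i=1}^3 \bigl(\floor{\ip{\psi_{j,i}}{b}} - v_{j,i}\bigr).
\]
By \eqref{eq:reading}, $8E_j = \beta_j(b)-\alpha_j(a)$. For $0 \le j<k$, let
\[
p_j = 21^{k-1-j}(21\alpha_j-\alpha_{j+1}), \qquad q_j = 21^{k-1-j}(21\beta_j-\beta_{j+1}).
\]
Then
\begin{equation}
\label{eq:term}
p_j(a)-q_j(b) = 8 \cdot 21^{k-1-j}\,(E_{j+1}-21E_j),
\end{equation}
and \eqref{eq:telescope} says that $\sum_j p_j(a) > \sum_j q_j(b)$ on the box.
By \eqref{eq:size}, all $p_j$ and $q_j$ are integers of absolute value at most $R = 2^{O(K)} = 2^{O(\ell)}$.

By Lemma~\ref{lem:count}, it remains to separate each box
\[
(\{a \in A : p_j(a) \ge c\},\ \{b \in B : q_j(b)<c\})
\]
in depth $d+O(\ell)$. On such a box, $E_{j+1}>21E_j$ by \eqref{eq:term}. Inspect it at $Z_j \cup Z_{j+1}$.
A resulting box on which $\delta$ is $(Z_j \cup Z_{j+1})$-positive is void, by Lemma~\ref{lem:growth}.
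Every other resulting box is separated in depth $d+O(\ell)$, by Lemma~\ref{lem:inspect}.
\end{proof}

\subsection{The End of the Search}
\label{sec:end}
Let $j = \floor{t_K}+1$. Let $k^*$ be the last round that moves, if there is one; in that case $t_K = t_{k^*}+L_{k^*}$.
Put
\[
Z^* = Z_K \cup Z_{k^*} \cup \{0,j,j+1\}.
\]
If no round moves, all references to $k^*$ are to be omitted.

\begin{lemma}
\label{lem:end}
Suppose that $\delta$ is $Z^*$-positive, $E_K \le 0$ and $E_{k^*} \le 0$. Then $j<m$ and $\delta_j > 0 \ge \delta_{j+1}$.
\end{lemma}
\begin{proof}
All vectors compared below are $Z^*$-affine, so the inequalities between them pass to their inner products with $\delta$.
By Observation~\ref{obs:reading}(ii), the overflows of rounds $K$ and $k^*$ are nonnegative. Hence they are all zero.

We first show that $U(t_K)>0$.
If no round moves, then $t_K=-1$, and $\omega_{-1}$ dominates the unit vector at $0$. So $U(t_K) \ge \delta_0 = 1$.
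Otherwise, consider round $k^*$, with state $(t,P,Q)$ and step $L$.
Its readings satisfy $v_3 \ge 5$ and $v_1 \le 7$.
Observation~\ref{obs:reading}(i) gives $U(t)>4Q/7$ and $T(t)<8P/7$. By \eqref{eq:convex},
\[
U(t_K) = U(t+L) \ge U(t) - L\,T(t) > \frac{4Q}{7} - \frac{Q}{2P}\cdot\frac{8P}{7} = 0 .
\]

Since $\omega_{t_K} \le (m+1)\sigma_{t_K}$, the integer $T(t_K)$ is positive too.
Thus $T(t_K) \ge 1$, and in particular $j \le m$.
Round $K$ has no overflow, so $T(t_K)<8P_K/7$ and $U(t_K)<8Q_K/7$. By \eqref{eq:product},
\[
U(t_K) \le T(t_K)\,U(t_K) < \tfrac{64}{49}P_KQ_K < 1 .
\]
As $j>t_K$, we have $\sigma_j \le \omega_{t_K}$. So the integer $T(j)$ is less than $1$, that is, $T(j) \le 0$.
It follows that $\delta_j = T(t_K)-T(j) \ge 1$. By \eqref{eq:delta}, $j \ne m$.
Finally, $T(j+1) \ge 0$ by positivity, and so $\delta_{j+1} = T(j)-T(j+1) \le 0$.
\end{proof}

\begin{proof}[Proof of the depth bound in Theorem~\ref{thm:separate}]
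Run the search, and inspect each resulting box at its set $Z^*$. This uses depth $18(K+1)+O(\ell) = O(\ell)$.
Consider a non-void box obtained in this way.
By Lemma~\ref{lem:inspect}, we may assume that $\delta$ is $Z^*$-positive on it.
The probes of rounds $K$ and $k^*$ are $Z^*$-affine, so $E_K$ and $E_{k^*}$ are constant on the box.
If one of them is positive, Lemma~\ref{lem:overflow} separates the box in depth $d+O(\ell)$.

Otherwise, Lemma~\ref{lem:end} gives $j<m$, $a_j<b_j$ and $a_{j+1} \ge b_{j+1}$.
The unit vectors at $j$ and $j+1$ are $\sigma_{t_K}-\sigma_j$ and $\sigma_j-\sigma_{j+1}$, which are $Z^*$-affine.
So these four coordinates are constant on the box, and the second assumption separates it in depth $d$.
\end{proof}

\subsection{Complexity of the Construction}
\label{sec:complexity}
Above the given formulas, the construction has depth $O(\ell)$ and hence $2^{O(\ell)} = (nm)^{O(1)}$ nodes.
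The states and probes are rational, with bit length polynomial in $\ell$.
On a non-void box, the revealed values determine which case of the proof applies, by a direct calculation.
The only remaining task is to recognize void boxes and to tell which side is empty.
We describe the test for $A$; the test for $B$ is the same.

Call a condition on $a$ \emph{local} if it depends on just one of the pairs $S_{-1}(a),\dots,S_m(a)$.
Call it \emph{additive} if it compares a sum $\sum_{i=-1}^m g_i(S_i(a))$ with a constant, where the $g_i$ are
polynomial-time computable and take integer values of absolute value $2^{O(\ell)}$.
For every probe $\psi$, the number $\floor{\ip{\psi}{a}}$ is a function of one such pair.
Therefore the search and the inspections impose only local conditions.
An application of Lemma~\ref{lem:count} imposes one more condition on each box below it, either $\sum_i p_i(a)=z$ or $p_i(a) \ge c$.
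In both of our applications this condition is additive. (In Lemma~\ref{lem:inspect}, note that $a_i$ is the first entry of $S_{i-1}(a)-S_i(a)$.)
These applications are nested at most twice.

So every set $A$ that occurs is cut out of $\A$ by local conditions and at most two additive ones.
We test it for emptiness by dynamic programming.
Choose $a_m, a_{m-1}, \dots, a_0$ in turn, and remember only the current pair $S_i(a)$ and the partial sums of the additive conditions.
Check each local condition when its pair is reached, and check the additive conditions at the end.
There are $2^{O(\ell)}$ possibilities to remember at each step, so the test takes polynomial time.
This completes the proof of Theorem~\ref{thm:separate}.

\section{Weighted Threshold Functions}
\label{sec:threshold}
We now define profiles for a weighted threshold function $f$ and verify the two assumptions of Section~\ref{sec:separation}.

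\subsection{Integer Weights}
Real weights can be replaced by rational ones without changing $f$:
lower $\theta$ slightly so that no input has weight exactly $\theta$, and then perturb all the numbers, keeping the weights nonnegative.
The bit length is controlled by the following result.

\begin{theorem}[\cite{FT87}]
Given $w \in \mathbb Q^r$ and an integer $M \ge 2$, one can find in polynomial time a vector $\bar w \in \mathbb Z^r$ with
$\lVert \bar w \rVert_\infty \le 2^{4r^3}M^{r(r+2)}$ such that $\ip{w}{z}$ and $\ip{\bar w}{z}$ have the same sign
for every $z \in \mathbb Z^r$ with $\lVert z \rVert_1 \le M-1$.
\end{theorem}

Apply this to $(w_1,\dots,w_n,\theta)$ with $M=n+2$.
The vectors $z=(x,-1)$ show that $f$ is unchanged, and the unit vectors show that the weights stay nonnegative.
If $\theta \le 0$, then $f$ is constant.
So we may assume that the $w_i \ge 0$ and $\theta \ge 1$ are integers with $O(n^3)$ bits.

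\subsection{Carries}
Let $N=n+1$, and let $m$ be least such that $N^m$ exceeds $\theta$ and all the weights. Then $m=O(n^3)$ and $\ell = O(\log n)$.
Put $w_0 = N^m-\theta$. For $0 \le i \le n$, write $w_i = \sum_{j=0}^{m-1} w_{i,j}N^j$ with digits $w_{i,j} \in \{0,\dots,n\}$.
For an input $x$, define the column sums and the carries by
\[
s_j(x) = w_{0,j}+\sum_{i=1}^n w_{i,j}x_i, \qquad c_0(x)=0, \qquad
c_{j+1}(x) = \Bigl\lfloor \frac{c_j(x)+s_j(x)}{N} \Bigr\rfloor .
\]
If $c_j \le n$, then $c_j+s_j \le n+nN < N^2$. By induction, all carries lie in $\{0,\dots,n\}$.
The last carry is $c_m(x) = \floor{(w_0+\sum_i w_ix_i)/N^m}$, so $f(x)=1$ if and only if $c_m(x) \ge 1$.

Take $X=f^{-1}(1)$ and $Y=f^{-1}(0)$, with profiles
\[
\pa(x) = (c_0(x),\dots,c_m(x)) \in \A, \qquad \pb(y) = (c_0(y)+1,\dots,c_m(y)+1) \in \B .
\]

\begin{lemma}
\label{lem:carries}
These profiles satisfy both assumptions of Section~\ref{sec:separation} with $d=O(\log n)$,
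and the required formulas can be constructed in polynomial time.
\end{lemma}
\begin{proof}
For any integer $z$, the test $[\,s_j \ge z\,]$ has a formula of depth $O(\log n)$:
apply Theor~\ref{thm:aks} to a list in which $x_i$ is repeated $w_{i,j} \le n$ times.
We show that one such test suffices for each box.

Consider a box of the first kind. If $j=0$, it is void. Let $j \ge 1$.
If $c_j(x) \ge c$, then $s_{j-1}(x) \ge Nc-c_{j-1}(x) \ge Nc-n$.
If $c_j(y)+1<c$, then $c_j(y) \le c-2$, and so $s_{j-1}(y)<N(c-1)<Nc-n$.
Thus $[\,s_{j-1} \ge Nc-n\,]$ separates the box.

Consider a box of the second kind, with $u<v$ and $u' \ge v'$.
If $c_j(x)=u$ and $c_{j+1}(x)=u'$, then $s_j(x) \ge Nu'-u$.
If $c_j(y)=v-1$ and $c_{j+1}(y)=v'-1$, then $v-1+s_j(y) \le Nv'-1$. Hence $s_j(y) \le Nv'-v<Nu'-u$.
Thus $[\,s_j \ge Nu'-u\,]$ separates the box.
\end{proof}

A formula that separates $(\A,\B)$ computes $f$.
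So Theorem~\ref{thm:separate} and Lemma~\ref{lem:carries} together prove Theorem~\ref{thm:main}.

\subsection{Consequences}
We prove the three parts of Corollary~\ref{cor:main}.

\paragraph{(i) Secret sharing:}
Take the formula of Theorem~\ref{thm:main}, eliminate its constants, and apply the scheme of Benaloh and Leichter \cite{BL88}.
The secret is placed at the root. An OR gate passes its value to both children.
An AND gate with value $s$ passes $r$ and $s-r$, for a fresh uniformly random $r$.
Party $i$ receives the values at the leaves labelled $x_i$.
By \cite{BL88}, a set of parties that satisfies the formula can recover the secret, and the shares of any other set are independent of it.
The scheme is linear and uses one field element per leaf.
For rational weights, sharing and reconstruction take polynomial time.

\paragraph{(ii) Minimum knapsack:}
Given sizes $w_i>0$, a demand $0<\theta \le \sum_i w_i$ and costs $\kappa_i \ge 0$, the problem is to minimize $\ip{\kappa}{x}$ over
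$x \in \{0,1\}^n$ with $\sum_i w_ix_i \ge \theta$.
Write $w(J) = \sum_{i \in J} w_i$.
For a set $J$ with $u_J = \theta-w(J)>0$, the \emph{knapsack cover inequality} is
\[
\sum_{i \notin J} \min(w_i,u_J)\,x_i \ge u_J .
\]
Every real $x \ge 0$ that satisfies all these inequalities costs at least half the optimum \cite{CFLP00,CS15}.
An extended formulation of a polytope is a linear system that projects onto it, and its size is the number of inequalities.

\begin{lemma}
\label{lem:knapsack}
For every $\eta \in (0,1)$, there is a polytope $\Pi \subseteq [0,1]^n$ with an extended formulation of size $n^{O(1)}/\eta$
that contains all feasible $0/1$ points, such that $x/(1-\eta)$ satisfies all knapsack cover inequalities for every $x \in \Pi$.
\end{lemma}

This lemma is the reduction of \cite{BFHS18} applied to Theorem~\ref{thm:main}. Appendix~\ref{sec:appendix} gives a direct proof.
The integrality gap of $\Pi$ is at most $2/(1-\eta)$, which equals $2+\varepsilon$ for $\eta = \varepsilon/(2+\varepsilon)$.

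\paragraph{(iii) Threshold circuits:}
In a monotone circuit of depth $D$ with $s$ wires, replace each weighted threshold gate by its formula.
The result has depth $O(D\log s)$, which is $O(\log n)$ when $D$ is constant and $s$ is polynomial.

\section{Discussion}
The exponent in Theorem~\ref{thm:main} is very large. It comes from the $18(K+1)$ levels of the search and from three nested uses of the AKS network.
The secret sharing scheme is therefore not practical, and it would be useful to find one with a small exponent.
Replacing the majority formulas by Shamir's scheme is a natural first step.

The order on the carries is essential to our argument.
The fork game of Grigni and Sipser \cite{GS95} also asks where two sequences pass between agreement and disagreement,
and it needs $\Omega(\log n\log m)$ bits for sequences of length $m$ over $n$ symbols.
Our game is easier because any negative entry of $\delta$ is also an answer.
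It would be interesting to know which other monotone dynamic programs allow this shortcut.
For minimum knapsack, our method stops at the gap of the knapsack cover inequalities, and we do not know whether
a cost-independent formulation of polynomial size can achieve gap $1+\varepsilon$.

\appendix
\section{The knapsack relaxation}
\label{sec:appendix}

The division into small and large items below follows \cite{BFHS18}, and the passage from formulas to polytopes follows \cite{FHW21}.
We use two standard facts. Sizes of extended formulations add under intersection.
The convex hull of a union of polytopes with formulations of sizes $h_1,\dots,h_r$ has a formulation of size at most $\sum_i (h_i+1)$ \cite{Bal79}.

\begin{lem:knapsack}
For every $\eta \in (0,1)$, there is a polytope $\Pi \subseteq [0,1]^n$ with an extended formulation of size $n^{O(1)}/\eta$
that contains all feasible $0/1$ points, such that $x/(1-\eta)$ satisfies all knapsack cover inequalities for every $x \in \Pi$.
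\end{lem:knapsack}
\begin{proof}
For a formula $F$, define $\Pi(F) \subseteq [0,1]^n$ recursively.
The leaves $0$, $1$ and $x_i$ give the empty set, the whole cube and the face $x_i=1$.
An AND gate gives the intersection, and an OR gate gives the convex hull of the union.
If $F$ has size $s$, then $\Pi(F)$ has an extended formulation of size $O(ns)$.
By induction, $\Pi(F)$ contains every $0/1$ point that satisfies $F$.
Moreover, if $F$ is false on the indicator vector of a set $J$, then
\begin{equation}
\label{eq:cover}
\sum_{i \notin J} x_i \ge 1 \qquad \text{for all } x \in \Pi(F).
\end{equation}
This is clear at a false leaf. A false AND gate has a false child, and a false OR gate has two, so \eqref{eq:cover} passes to every false gate.

\textbf{Construction:}
Order the items so that $w_1 \le \dots \le w_n$, and write $[k]=\{1,\dots,k\}$.
Let $\Pi_0=\Pi(F)$, where $F$ is the formula of Theorem~\ref{thm:main} for the knapsack constraint.
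For $1 \le k \le n$, put $g_k=\eta w_k$.
For each integer $r$ with $0 \le r \le k/\eta$, let $F_{k,r}$ be the formula of Theorem~\ref{thm:main} for
\[
\Bigl[\ \sum_{i>k} w_ix_i \ge \theta-(r+1)g_k\ \Bigr],
\]
and let $\Pi_{k,r} = \{x \in \Pi(F_{k,r}) : \sum_{i \le k} w_ix_i \ge rg_k\}$.
Let $\Pi_k$ be the convex hull of $\bigcup_r \Pi_{k,r}$, and let $\Pi=\bigcap_{k=0}^n \Pi_k$.
The total size is $n^{O(1)}/\eta$.
A feasible $0/1$ point $x$ lies in $\Pi_0$, and it lies in $\Pi_{k,r}$ for $r=\floor{\sum_{i \le k} w_ix_i/g_k}$. So it lies in $\Pi$.

\textbf{The inequalities:}
Fix $J$ with $u=u_J>0$, and let $k$ be the number of items with $w_i<u$.
We show that $\sum_{i \notin J}\min(w_i,u)\,x_i \ge (1-\eta)u$ on $\Pi_k$.
For $k=0$, this follows from \eqref{eq:cover}.
For $k \ge 1$, by convexity it suffices to consider $x \in \Pi_{k,r}$.

Case 1: $w(J \setminus [k])<\theta-(r+1)g_k$.
Then $F_{k,r}$ is false on $J \cup [k]$. By \eqref{eq:cover}, $\sum_{i>k,\,i \notin J} x_i \ge 1$.
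Each of these variables has coefficient $u$, so the left side is at least $u$.

Case 2: $w(J \setminus [k]) \ge \theta-(r+1)g_k$.
Then $w(J \cap [k]) = \theta-u-w(J \setminus [k]) \le (r+1)g_k-u$. Since $x \le 1$ and $w_k<u$,
\[
\sum_{i \le k,\ i \notin J} w_ix_i \ \ge\ rg_k-w(J \cap [k]) \ \ge\ u-g_k \ \ge\ (1-\eta)u .
\]
These variables have coefficient $\min(w_i,u)=w_i$, so the inequality holds in this case too.
\end{proof}

\end{document}
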